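\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Rc}{\mathcal R}
\newcommand{\HT}{\mathrm{HT}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{On the Siegel disks of the semistandard map\\ and a conjecture of Marmi, Moussa and Yoccoz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}{\sc Abstract}\end{center}
\begin{quote}
{\footnotesize Let $r(\alpha)$ be the radius of the Siegel disk of rotation number $\alpha$ of the semistandard map, and let $B$ be the Brjuno function. Davie proved in 1994 that $\log r+2B$ is bounded. We show that this function is H\"older continuous with exponent $1/2$ on the rotation numbers of high type, and that the exponent is best possible. The proof rests on a near-parabolic renormalization in two complex variables which leaves a neighbourhood of the semistandard map invariant. It yields a functional equation under the Gauss map, and hence an exact series for $\log r$.}
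\end{quote}

\begin{center}{\sc Keywords}\end{center}
\begin{quote}
{\footnotesize Semistandard map, Brjuno function, Continued fractions, Renormalization}
\end{quote}

\tableofcontents

\section{Introduction}

Write $e(x)=\exp(2\pi ix)$ and let
\[
F(x,y)=\bigl(x+y+e(x),\ y+e(x)\bigr)\qquad(x\in\C/\Z,\ y\in\C).
\]
This is the \emph{semistandard map}, introduced by Greene and Percival \cite{GP} as a model for the breakup of invariant curves of area-preserving maps. In the variables $z=e(x)$ and $y$ it is an automorphism of $\C^2$ which fixes every point of the line $z=0$. For irrational $\alpha$ there is a unique formal curve
\begin{equation}\label{curve}
h(t)=\bigl(z(t),y(t)\bigr)=\bigl(t+O(t^2),\ \alpha+O(t)\bigr)
\end{equation}
such that $F(h(t))=h(e(\alpha)t)$. We denote its radius of convergence by $r(\alpha)$. Up to a constant factor, $r$ is the \emph{critical function} of the semistandard map.

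Let $\|\cdot\|$ be the distance to the nearest integer. Put $\alpha_0=\|\alpha\|$, $\alpha_{j+1}=\|1/\alpha_j\|$, $\beta_{-1}=1$ and $\beta_j=\alpha_0\cdots\alpha_j$. The Brjuno function of Yoccoz \cite{Yoccoz} is
\[
B(\alpha)=\sum_{j\ge0}\beta_{j-1}\log(1/\alpha_j),
\]
and $\alpha$ is a Brjuno number when this sum is finite. Davie \cite{Davie} proved that $r(\alpha)>0$ exactly for these numbers, and that
\[
\Upsilon(\alpha)=\log r(\alpha)+2B(\alpha)
\]
is bounded.

Marmi's computations \cite{Marmi} indicate that $\Upsilon$ is continuous, as is the analogous error term for the quadratic polynomial. Marmi, Moussa and Yoccoz \cite{MMY} conjectured that the latter is H\"older continuous with exponent $1/2$. They also proposed that $B$ describes the singularities of critical functions in general, up to a term of this regularity; see \cite{MM} and \cite{BG2} for the question in the area-preserving setting. For the quadratic polynomial, Buff and Ch\'eritat \cite{BC} proved continuity, and Cheraghi and Ch\'eritat \cite{CC} proved the conjecture for rotation numbers of high type. For the semistandard map we know of no published regularity result beyond Davie's bound.

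Let $a_{j+1}$ be the integer nearest to $1/\alpha_j$. The set $\HT_N$ of numbers of \emph{high type} consists of the irrationals with $a_j\ge N$ for all $j\ge1$. No upper bound is imposed on the $a_j$, so both Brjuno and non-Brjuno numbers are dense in $\HT_N$.

\begin{theo}\label{main}
There is an integer $N$ such that $\Upsilon$ extends from the Brjuno numbers of $\HT_N$ to a function on $\HT_N$ satisfying
\[
|\Upsilon(\alpha)-\Upsilon(\alpha')|\ll|\alpha-\alpha'|^{1/2}.
\]
This function is not H\"older continuous with any exponent greater than $1/2$ on any non-empty relatively open subset of $\HT_N$. Moreover
\begin{equation}\label{atzero}
\Upsilon(\alpha)=\log(4\pi)+3\alpha_0\log\alpha_0+O(\alpha_0)\qquad(\alpha\in\HT_N).
\end{equation}
\end{theo}

The H\"older estimate is unaffected if $B$ is defined with the ordinary continued fraction, because the two versions differ by a $1/2$-H\"older function (\cite{MMY}, Theorem 4.6). We do not compute $N$, and we do not settle the question for rotation numbers with small partial quotients.

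Theorem \ref{main} comes from an expansion of $\Upsilon$ along the continued fraction. To obtain it, we place $F$ in a family. For $0<\theta\le1$, let $\Gc_\theta$ be the set of maps
\begin{equation}\label{form}
G(x,y)=\bigl(x+y+zP(z,y),\ y+zQ(z,y)\bigr),\qquad z=e(x),
\end{equation}
where $P$ and $Q$ are holomorphic on the unit bidisk $\D^2$, with $|P-1|\le\theta$, $|Q-1|\le\theta$ and $Q(0,0)=1$. In \S\ref{sec:inv} we attach two quantities to such a map. At an irrational $\alpha$, the number $\varrho(G,\alpha)$ is the radius of the largest invariant disk \eqref{curve} contained in $\D^2$. At a rational $\alpha$, the number $\ell(G,\alpha)$ measures the first resonant term of $G$ and takes the place of $\log\varrho$. These quantities obey the following functional relations.

\begin{theo}\label{renorm}
There are $\theta$ and $N$ with the following property. To every $G\in\Gc_\theta$ and every integer $n\ge N$ one can associate a map $\Rc_nG\in\Gc_\theta$, whose coefficients $P$ and $Q$ are $1+O(n^{-1/2})$, and a function $\gamma=\gamma_{G,n}$ such that, for $\alpha=1/(n-\eta)$ with $-\frac12\le\eta\le\frac12$,
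\begin{align}
\ell(G,\alpha)&=2\log\alpha+\gamma(\alpha)+\alpha\,\ell(\Rc_nG,\eta)&&(\alpha\text{ rational}),\label{eqrat}\\
\log\varrho(G,\alpha)&\ge2\log\alpha+\gamma(\alpha)+\alpha\log\varrho(\Rc_nG,\eta)&&(\alpha\text{ irrational}).\label{eqirr}
\end{align}
Uniformly in $G$ and $n$,
\begin{equation}\label{gamma}
\gamma(\alpha)=\log(4\pi)+c(G)\,\alpha\log\alpha+O(\alpha),\qquad\gamma'(\alpha)\ll\log(1/\alpha),
\end{equation}
where $c(G)\in[2,4]$ does not depend on $n$, and $c(F)=3$.
\end{theo}

The map $\Rc_nG$ is a return map of $G$. It depends on the integer $n$ but not on $\alpha$, since the rotation number is one of the coordinates of the phase space. For this reason we need no contraction property of $\Rc_n$. Iterating Theorem \ref{renorm} gives functions $\gamma_0,\gamma_1,\dots$, defined in \S\ref{sec:series}, and the following identity.

\begin{prop}\label{series}
For every Brjuno number $\alpha\in\HT_N$,
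\[
\Upsilon(\alpha)=\sum_{j\ge0}\beta_{j-1}\gamma_j(\alpha_j).
\]
\end{prop}

Several earlier ideas enter the argument. Return maps on a sector are the basis of the work of Yoccoz \cite{Yoccoz} and of Inou and Shishikura \cite{IS} in one variable. The use of a resonant coefficient at the rationals follows \cite{BC}, and the passage from a functional equation to the exponent $1/2$ follows \cite{MMY} and \cite{CC}. The invariant class used in \cite{CC} is defined by a covering property with one critical point, which has no counterpart for an automorphism of $\C^2$.

We rely instead on a complex form of Chirikov's principle \cite{Chirikov} that the return map near a separatrix is approximately a standard map. Treschev \cite{Treschev} made this principle rigorous in the real setting. Renormalization of area-preserving maps is also the subject of an unpublished manuscript of Davie \cite{Davie2}, which we have not seen. Our estimate for the difference of two invariant curves uses the method of Lazutkin and Gelfreich \cite{Gelfreich}. The number $\Theta_n(F)$ of \S\ref{sec:return} plays the part of Lazutkin's constant, whose non-vanishing is due to Suris \cite{Suris}; we prove the lower bound that we need directly. Apart from standard analysis, the only outside result used in the proofs is a theorem of P\"oschel, recalled in \S\ref{sec:disks}.

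The paper is organized as follows. A distortion estimate for continued fractions is proved in \S\ref{sec:cf}. The quantities $\varrho$ and $\ell$ are studied in \S\ref{sec:inv}. In \S\ref{sec:flow} we approximate $G$ by a flow, and in \S\ref{sec:ren} we construct $\Rc_nG$ and prove Theorem \ref{renorm}. Proposition \ref{series} is proved in \S\ref{sec:series} and Theorem \ref{main} in \S\ref{sec:end}.

For neighbouring questions we refer to Berretti and Gentile \cite{BG1} on the standard map, to Chavaudret and Marmi \cite{CM} on maps with several harmonics, and to Tangerman \cite{Tangerman} on the boundaries of the disks.

\section{Continued fractions}\label{sec:cf}

\subsection{Cells}

We write $\eta_j=a_{j+1}-1/\alpha_j=\pm\alpha_{j+1}$, and call the pair formed by $a_{j+1}$ and this sign the \emph{symbol} of index $j$. Fix the symbols of indices $0,\dots,k-1$ and let $\alpha_k$ run through $[0,\frac12]$. Then $\alpha_{k-1},\dots,\alpha_0$ are smooth functions of $\alpha_k$, and $\alpha_0$ runs through a closed interval, called a \emph{cell of depth $k$}. All our partial quotients are at least $5$, so $\alpha_j\le\frac12$ throughout.

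\subsection{Distortion in a cell}

\begin{lem}\label{distortion}
In a cell of depth $k$, the function $\beta_{k-1}$ varies by a bounded factor, and
\[
\Bigl|\frac{d\alpha_0}{d\alpha_k}\Bigr|=\beta_{k-1}^2,\qquad\frac{d\beta_{k-1}}{d\alpha_k}\ll\beta_{k-1}.
\]
If the functions $\psi_j$ satisfy $\psi_j(u)\ll1/u$ and $\psi_j'(u)\ll1/u$ uniformly, then
\[
\frac{d}{d\alpha_k}\sum_{j<k}\beta_{j-1}\psi_j(\alpha_j)\ll\beta_{k-1}.
\]
\end{lem}

\begin{proof}
For $j\le k$ we have $|d\alpha_j/d\alpha_k|=(\beta_{k-1}/\beta_{j-1})^2$. Therefore
\[
\Bigl|\frac{d\log\beta_{j-1}}{d\alpha_k}\Bigr|\le\sum_{i<j}\alpha_i(\alpha_{i+1}\cdots\alpha_{k-1})^2\ll(\beta_{k-1}/\beta_{j-1})^2.
\]
The first assertions follow. The derivative of $\beta_{j-1}\psi_j(\alpha_j)$ is $\ll\beta_{k-1}^2/\beta_j\le2^{j+1-k}\beta_{k-1}$, and we sum over $j<k$.
\end{proof}

\section{Invariant disks and resonant coefficients}\label{sec:inv}

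We pass freely between the coordinates $(x,y)$ and $(z,y)$. Differences of points are always taken in the coordinates $(x,y)$.

\subsection{The radius $\varrho$}\label{sec:disks}

Let $G\in\Gc_1$, let $\alpha\in(-1,1)$ be irrational, and put $\nu=e(\alpha)$. Write the curve \eqref{curve} as $z=t\,e(u(t))$, $y=\alpha+v(t)$, with $u(0)=v(0)=0$. The equation $G(h(t))=h(\nu t)$ becomes
\begin{equation}\label{uv}
v(\nu t)-v(t)=zQ(z,y),\qquad u(\nu t)-u(t)=v(t)+zP(z,y),
\end{equation}
and it determines $u$ and $v$ recursively. We let $\varrho(G,\alpha)$ be the supremum of the radii of the disks on which $h$ converges and takes its values in $\D^2$. The zero set of $z(t)/t$ is invariant under $t\mapsto\nu t$, hence empty. So $u$ is holomorphic on these disks. For $G=F$ it is holomorphic on $|t|<r(\alpha)$, for the same reason.

\begin{lem}\label{siegel}
For $\alpha^*=\sqrt2-1$, the radius $\varrho(G,\alpha^*)$ has a positive lower bound on $\Gc_1$.
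\end{lem}

\begin{proof}
We use the following case of P\"oschel's theorem \cite{Poschel}. Suppose that a holomorphic germ of $\C^2$ has a fixed point with distinct eigenvalues $\nu_1,\nu_2$, and that $|\nu_1^k-\nu_j|\gg k^{-A}$ for some $A$, all $k\ge2$ and $j=1,2$. Then there is an analytic invariant disk, tangent to the eigenspace of $\nu_1$, on which the germ is analytically conjugate to $t\mapsto\nu_1t$.

At $(0,\alpha^*)$ the eigenvalues of \eqref{form} are $e(\alpha^*)$ and $1$. Hence $u$ and $v$ converge for every $(P,Q)$ in the Banach space of pairs of bounded holomorphic functions on $\D^2$. By \eqref{uv}, their coefficients $u_k,v_k$ are continuous polynomials of degree at most $k$ on this space. Baire's theorem gives a ball on which $|u_k|,|v_k|\le C^k$ for all $k$. Bernstein's inequality on the complex lines through its centre gives the same bound, with a larger $C$, on every bounded set. The lemma follows.
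\end{proof}

\subsection{The quantities $\kappa$ and $\ell$}

Let $G$ be any germ of the form \eqref{form} at a point $(z,y)=(0,p/q)$, with $p/q$ in lowest terms. Write
\[
G^q(x,y)=(x+p+d_1,\ y+d_2).
\]
The functions $d_1=qy-p+O(z)$ and $d_2=O(z)$ are holomorphic in $(z,y)$. In particular $d_1=0$ is a smooth curve through $(0,p/q)$, transverse to $z=0$.

\begin{lem}\label{kappa}
There is a unique number $\kappa=\kappa(G,p/q)$ such that
\[
d_2=\kappa z^q+o(|z|^q)+O(|zd_1|)\qquad\bigl((z,y)\to(0,p/q)\bigr).
\]
\end{lem}

\begin{proof}
Start with $\tilde y=y$. If $\tilde y\circ G-\tilde y=b(y)z^j+O(z^{j+1})$ with $1\le j<q$, subtract $b(y)z^j/(e(jy)-1)$ from $\tilde y$. After finitely many steps we have a holomorphic germ with
\begin{equation}\label{tildey}
\tilde y=y+O(z),\qquad\tilde y\circ G-\tilde y=z^qb(z,y).
\end{equation}
Then $\tilde y\circ G^q-\tilde y$ equals both $(qb(0,p/q)+o(1))z^q$ and $d_2+O(|z|(|d_1|+|d_2|))$. So $\kappa=qb(0,p/q)$ has the required property. Uniqueness is seen on the curve $d_1=0$.
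\end{proof}

We put
\[
\ell(G,p/q)=-\frac1q\log\bigl(q^2|\kappa(G,p/q)|\bigr)\in(-\infty,+\infty].
\]
Since $\kappa(G,0)=Q(0,0)$, we have $\ell(G,0)=0$ for $G\in\Gc_1$.

Let $J(z,y)=(-\bar z,-\bar y)$ and $G^*=JGJ$. This operation replaces $P(z,y)$ by $\overline{P(-\bar z,-\bar y)}$, and likewise for $Q$. It preserves $\Gc_\theta$ and fixes $F$, and
\begin{equation}\label{sym}
\varrho(G^*,-\alpha)=\varrho(G,\alpha),\qquad\ell(G^*,-\alpha)=\ell(G,\alpha).
\end{equation}
As $F$ also commutes with $y\mapsto y+1$, we have $r(\alpha)=r(\|\alpha\|)$.

\subsection{An upper bound for $\kappa$ near an irrational}

\begin{prop}\label{upper}
Let $\alpha$ be irrational, $0<R<r(\alpha)$ and $C>0$. If $|\alpha-p/q|\le Cq^{-2}$ and $q$ is large enough, then $|\kappa(F,p/q)|\le R^{-q}$.
\end{prop}

\begin{proof}
Put $t=e(\vartheta)$, so that $h$ is given by $x=\vartheta+u(t)$, $y=\alpha+v(t)$. The derivatives $x_\vartheta$ and $y_\vartheta$ are holomorphic in $|t|<r(\alpha)$, and equal $1$ and $0$ at $t=0$. Their common zero set is invariant under an irrational rotation, hence empty. So there are holomorphic functions $k_1,k_2$ with $x_\vartheta k_2-y_\vartheta k_1=1$. We have $k_2(0)=1$. Subtracting a constant multiple of $(x_\vartheta,y_\vartheta)$, we may assume $k_1(0)=0$.

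The map $(t,\xi)\mapsto(x+\xi k_1,\,y+\xi k_2)$ is a local biholomorphism along $\xi=0$, where its Jacobian with respect to $(\vartheta,\xi)$ is $1$. Since $F$ preserves $dx\wedge dy$, it lifts near $\xi=0$ to
\[
(\vartheta,\xi)\longmapsto\bigl(\vartheta+\alpha+b(t)\xi+O(\xi^2),\ \xi+O(\xi^2)\bigr),\qquad b(0)=1.
\]
The remainders are holomorphic in $(t,\xi)$, and uniform on compact subsets of $|t|<r(\alpha)$.

Let $|t|\le R$ and $|\xi|\le2Cq^{-2}$. For $j\le q$ the iterates satisfy $\xi_j=\xi+O(jq^{-4})$ and $\vartheta_j=\vartheta+j\alpha+O(jq^{-2})$. The averages of $b$ along the rotation tend uniformly to $b(0)$, so
\[
\vartheta_q-\vartheta-p=q\alpha-p+q\xi+o(1/q).
\]
By Rouch\'e's theorem the left side has a unique zero $\xi(t)$ in $|\xi|<2Cq^{-2}$. It is holomorphic in $t$, and $\xi(0)=p/q-\alpha$.

Let $\psi(t)$ be the value of $\xi_q-\xi$ at $(t,\xi(t))$, so that $|\psi|\le1$. At the corresponding point of $\C^2$ we have $d_1=k_1\psi$ and $d_2=k_2\psi$, and $z\sim t$ as $t\to0$. Lemma \ref{kappa} gives $\psi(t)=\kappa t^q+o(t^q)$. Cauchy's inequality concludes the proof.
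\end{proof}

\subsection{A lower bound for $\kappa$ at $1/n$}

The exact power of $n$ in the next estimate is essential.

\begin{prop}\label{lower}
For $n\ge5$ we have $|\kappa(F,1/n)|\gg n\,(n^2/4\pi)^n$.
\end{prop}

\begin{proof}
Let $\nu=e(1/n)$ and $D_j=4\sin^2(\pi j/n)$. Consider the curve $h$ given by
\[
z(t)=t\,e(u(t))=\sum_{j\ge1}z_jt^j,\qquad y(t)=1/n+u(t)-u(t/\nu),
\]
where $u(t)=-\sum_{j<n}z_jt^j/D_j$ is determined recursively. Both components of $F(h(t))-h(\nu t)$ equal
\[
z(t)-u(\nu t)+2u(t)-u(t/\nu)=z_nt^n+O(t^{n+1}).
\]
With $\tilde y$ as in \eqref{tildey}, it follows that $\tilde y(F(h(t)))=\tilde y(h(\nu t))+z_nt^n+O(t^{n+1})$. The series $\tilde y(h(\nu t))$ and $\tilde y(h(t))$ have the same coefficient of $t^n$. Hence $b(0,1/n)=z_n$ and $\kappa(F,1/n)=nz_n$.

Put $z_j=b_j(n^2/4\pi i)^{j-1}$. It remains to show that $b_n\gg n^2$. We have $b_1=1$, and the identity $tz'=z(1+2\pi itu')$ gives, for $2\le k\le n$,
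\[
(k-1)b_k=\frac{8\pi^2}{n^2}\sum_{j=1}^{k-1}\frac{jb_jb_{k-j}}{D_j}\ge\sum_{j=1}^{k-1}\frac{2jb_jb_{k-j}}{\min(j,n-j)^2}.
\]
All terms are positive, and $b_k\ge k$ by induction.

Let $m=\lfloor n/4\rfloor$ and $f_i=(n-i)b_{n-i}$ for $0\le i\le m$. Take $k=n-i$. Each term with $j\le n/2$ is at least $n/2$. Keeping also the terms $j=n-l$ with $i<l\le m$, we get
\[
f_i\ge\frac{n^2}5+\sum_{i<l\le m}\frac{2(l-i)}{l^2}f_l.
\]
Now
\[
\sum_{l>i}\frac{2(l-i)}{l(l+1)(l+2)}=\frac1{i+1},
\]
and the terms with $l>m$ contribute at most $2/(m+2)$ to this sum. Descending induction on $i$ therefore gives $f_i\ge n^2m/(10(i+1))$. For $i=0$ this reads $b_n\ge nm/10$.
\end{proof}

\section{The model flow}\label{sec:flow}

In this section and the next, $G$ belongs to $\Gc_1$ and the constants are independent of $G$. All our objects are obtained by algebraic operations, Weierstrass preparation, differential equations and uniform contractions. They therefore depend holomorphically on any parameter on which $P$ and $Q$ depend holomorphically.

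\subsection{Approximation of $G$ by a time-one map}

Give $y$ the weight $1$ and $z$ the weight $2$, and put $\delta=|y|+|z|^{1/2}$.

\begin{lem}\label{field}
There are polynomials $P_0,Q_0$ in $(z,y)$, of bounded degree and with bounded coefficients, such that $Q_0(0,0)=1$ and the time-one map $\varphi$ of
\[
X=(y+zP_0)\,\partial_x+zQ_0\,\partial_y
\]
satisfies $G-\varphi=O(|z|\delta^{21})$ near the origin. On a fixed neighbourhood of the origin there are holomorphic coordinates
\[
E=y^2-z/(\pi i)+O(\delta^3),\qquad Y=y+O(E),
\]
in which
\begin{equation}\label{normal}
X=zQ_0\,\partial_Y=\pi i\,U(E,Y)(Y^2-E)\,\partial_Y,\qquad U(0,0)=1.
\end{equation}
The number $\mu(G)=\partial_YU(0,0)$ is bounded, and $\mu(F)=0$.
\end{lem}

\begin{proof}
Write $X=\sum_{d\ge1}X_d$, where $X_d$ raises the weight by $d$ and $X_1=y\partial_x+z\partial_y$. For $d\ge2$, the part of weight $d$ of $x\circ\varphi-x$ is $X_dx$ plus an expression in $X_1,\dots,X_{d-1}$. The same holds for the part of weight $d+1$ of $y\circ\varphi-y$, with $X_dy$. These expressions are divisible by $z$, because each $X_j$ sends functions of $(z,y)$ to multiples of $z$. We can thus choose $X_2,\dots,X_{22}$ successively so that $G-\varphi$ is divisible by $z$ and has weighted order at least $23$.

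The field $X/z=2\pi i(y+zP_0)\partial_z+Q_0\partial_y$ is transverse to $y=0$. Let $E'$ be its first integral equal to $-z/(\pi i)$ on that line. Then $E'=y^2-z/(\pi i)+O(\delta^3)$. In the coordinates $(E',y)$ we have $X=zQ_0\partial_y$ and $zQ_0=\pi i(y^2-E')+O(\delta^3)$. Weierstrass preparation gives
\[
zQ_0=\pi i\,U\cdot\bigl((y-m)^2-E\bigr),
\]
where $m=O(E')$ and $E=E'+O(E'^2)$ are functions of $E'$. We put $Y=y-m$.

For $F$ the first step of the recursion gives $P_0=\frac12+O(\delta)$ and $Q_0=1-\pi iy+O(\delta^2)$. The level $E=0$ is the solution of $dz/dy=2\pi i(y+zP_0)/Q_0$ through the origin, namely $z=\pi iy^2(1+\pi iy+O(y^2))$. On it $Y=y$ and $zQ_0=\pi iy^2(1+O(y^2))$. So $\mu(F)=0$.
\end{proof}

\subsection{Time and energy coordinates}

Let $S_c=\{\zeta:|\Re\zeta|<c+2|\Im\zeta|\}$ and
\[
\Dc(M,c)=\bigl\{(s,E)\in\C^2:\ \Im s>M-\tfrac14|\Re s|,\ |E|<M^{-3},\ s\sqrt E\in S_c\bigr\}.
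\]
The choice of the square root is immaterial. On this set $|s|\ge M/2$. We write $\zeta=s\sqrt E$.

\begin{prop}\label{chart}
There is a constant $M_1$ with the following property. There are a holomorphic map $\Psi$ with values in $\D^2\setminus\{z=0\}$ and a holomorphic map $\widehat G(s,E)=(s+1,E)+f(s,E)$ such that, on $\Dc=\Dc(M_1,3/5)$,
\begin{equation}\label{fbound}
G\circ\Psi=\Psi\circ\widehat G,\qquad D^jf(s,E)\ll|s|^{2j-20}\quad(j=0,1,2).
\end{equation}
For $(s,E)\in\Dc$, the map $\Psi$ is defined and injective on a ball of radius $\gg|s|^{-8}$ centred at $(s+1,E)$.
\end{prop}

\begin{proof}
We first construct $\Psi$ on $\Dc(M_0,2/3)$, for a large constant $M_0$. Put $s_0=2iM_0$. For fixed $E$, each of the two conditions on $s$ defines a union of two convex sets containing $s_0$. The fibre is therefore star-shaped with respect to $s_0$.

The function
\[
Y_0(\tau)=i\sqrt E\cot(\pi\tau\sqrt E),
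\]
equal to $i/(\pi\tau)$ when $E=0$, satisfies $Y_0'=\pi i(Y_0^2-E)$. Suppose $|\tau-s|\le|s|/100$. Then $\zeta'=\tau\sqrt E$ satisfies $|\Re\zeta'|<\frac34+3|\Im\zeta'|$, so it stays away from the non-zero integers, and
\begin{equation}\label{Ybound}
Y_0\ll\frac{1+|\zeta|}{|s|}\ll\frac1{M_0},\qquad0<|Y_0^2-E|=\Bigl|\frac{E}{\sin^2\pi\zeta'}\Bigr|\ll\frac{\exp(-|\zeta|)}{|s|^2}.
\end{equation}
Solve $d\tau/ds=U(E,Y_0(\tau))$, with $\tau(s_0)=s_0$, along the segments issuing from $s_0$. As long as $|\tau-s|\le|s|/100$, we have $U=1+O(1/M_0)$ and hence $\tau-s\ll|s|/M_0$. If $M_0$ is large, the solution thus exists on the whole fibre and \eqref{Ybound} holds there. We fix such an $M_0$.

Let $\Psi(s,E)$ be the point with coordinates $E$ and $Y_0(\tau(s))$. By \eqref{normal}, $s\mapsto\Psi(s,E)$ is an orbit of $X$. By \eqref{Ybound}, it satisfies $0<|z|\ll|s|^{-2}\exp(-|\zeta|)$ and $\delta\ll(1+|\zeta|)/|s|$. Lemma \ref{field} now gives
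\begin{equation}\label{defect}
G(\Psi(s,E))-\Psi(s+1,E)\ll|s|^{-23}.
\end{equation}

Choose a holomorphic branch of $x$. Since $\partial_sx=y+zP_0$ is bounded, $(x,y)\ll|s|$. Moreover
\[
\Bigl|\frac{\partial(x,y)}{\partial(s,E)}\Bigr|=\frac1{2\pi|z|}\,\Bigl|\frac{\partial(z,y)}{\partial(E,Y)}\Bigr|\,|zQ_0|\asymp1.
\]
Changing $E$ by $\varepsilon|s|^{-2}$ changes $\zeta^2$ by $\varepsilon$. After increasing $M$ and slightly decreasing $c$, we may therefore apply Cauchy's inequalities with radius $\gg|s|^{-2}$. They give $D\Psi\ll|s|^3$ and $D^2\Psi\ll|s|^5$, and then $(D\Psi)^{-1}\ll|s|^3$.

So $\Psi$ is injective on a ball of radius $\gg|s|^{-8}$ about $(s+1,E)$. The image of this ball contains a ball of radius $\gg|s|^{-11}$ about $\Psi(s+1,E)$, on which the inverse has Lipschitz constant $\ll|s|^3$. By \eqref{defect} this defines $f$, with $f\ll|s|^{-20}$. One more application of Cauchy's inequalities gives \eqref{fbound}.
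\end{proof}

\subsection{Behaviour of $\Psi$ at infinity}

Let $E(\alpha)=\alpha^2+O(\alpha^3)$ be the value of $E$ at the fixed point $(z,y)=(0,\alpha)$.

\begin{prop}\label{lambda}
For small complex $\alpha$ with $|\arg\alpha|<1/100$ there is a holomorphic function $\lambda=\lambda_G$, with
\begin{equation}\label{loglambda}
\log\lambda(\alpha)=\log(4\pi i\alpha^2)+2\mu(G)\,\alpha\log\alpha+O(\alpha),
\end{equation}
such that the following holds locally uniformly in $\alpha$, when $\Re s$ is bounded. For $\Im s$ large, $\Psi(s,E(\alpha))$ depends only on $e(\alpha s)$, and
\begin{equation}\label{infinity}
\Psi(s,E(\alpha))=\Bigl(\alpha s+\frac{\log\lambda(\alpha)}{2\pi i},\ \alpha\Bigr)+o(1)\qquad(\Im s\to+\infty).
\end{equation}
\end{prop}

\begin{proof}
Let $\omega=\alpha+O(\alpha^2)$ be the value of $Y$ at $(0,\alpha)$. Then $E(\alpha)=\omega^2$. Along the orbit,
\[
Y=\omega\,\frac{1+w}{1-w},\qquad w=e(\omega\tau),
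\]
and $w\to0$ as $\Im s\to+\infty$. Near $Y=\omega$ the function $z$ is a coordinate on the level $E=\omega^2$, and $Xz=2\pi i\alpha z+O(z^2)$. We linearize this one-dimensional field by a coordinate $z+O(z^2)$. Along the orbit, that coordinate equals $\lambda e(\alpha s)$ for some $\lambda\ne0$. This proves everything except \eqref{loglambda}.

Comparing eigenvalues in \eqref{normal} gives $\alpha=\omega U(E,\omega)$. Also $z/w\to4\pi i\omega^2(1+O(\alpha))$, so
\[
\log\lambda=\log(4\pi i\alpha^2)+2\pi i\lim(\omega\tau-\alpha s)+O(\alpha).
\]
At $s_0$ we have $\omega\tau-\alpha s\ll|\alpha|^2$. Along the imaginary axis,
\[
d(\omega\tau-\alpha s)=\omega\bigl(U(E,Y)-U(E,\omega)\bigr)ds=\omega(Y-\omega)\Bigl(\mu+O\Bigl(\frac{1+|\zeta|}{|s|}\Bigr)\Bigr)d\tau.
\]
There $|w|\le\exp(-6|\zeta|)$, so $Y-\omega\ll|s|^{-1}\exp(-|\zeta|)$, and the error term integrates to $O(\alpha)$. Finally
\[
\int(Y-\omega)\,d\tau=\frac1{\pi i}\log\bigl(1-e(\omega s_0)\bigr)=\frac{\log\alpha}{\pi i}+O(1).\qedhere
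\]
\end{proof}

\section{The return map and the proof of Theorem \ref{renorm}}\label{sec:ren}

\subsection{On the solutions of a difference equation}

\begin{lem}\label{difference}
Let $\sigma,t_0\in\R$ and $0<\varepsilon\le1$. Let $\Phi(s,W)$ be holomorphic, with values in $\C^d$, on a neighbourhood of $\{\sigma+it:t\ge t_0\}\times\{W\in\C^d:|W|\le\varepsilon\}$. Suppose that $\Phi$ and its derivatives of order at most $2$ are bounded at $(\sigma+it,W)$ by $\phi(t)$, and put
\[
I(T)=\sup_{t\ge T}\phi(t)+\int_T^\infty\phi(t)\,dt.
\]
If $I(t_0)/\varepsilon$ is small enough, there is a function $W$, continuous on the half-strip $\sigma\le\Re s\le\sigma+1$, $\Im s\ge t_0+1$ and holomorphic inside it, such that
\[
W(s+1)-W(s)=\Phi(s,W(s))\qquad(\Re s=\sigma).
\]
It satisfies $W\ll I(t_0)$, and $W(s)\ll I(T)+\exp(-2\pi(\Im s-T))$ for $t_0\le T\le\Im s-1$. It depends holomorphically on parameters.
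\end{lem}

\begin{proof}
For $g\in L^1(\R)\cap H^1(\R)$, with norm $\|g\|_*=\|g\|_{L^1}+\|g\|_{H^1}$, and for $0\le u\le1$, put
\[
Sg(\sigma+u+it)=-i\int_t^\infty g+\frac1{2\pi}\int_\R\widehat g(k)\Bigl(\frac{\exp(uk)}{\exp(k)-1}-\frac1k\Bigr)\exp(ikt)\,dk.
\]
The multiplier is uniformly bounded and $\widehat g$ is integrable. So $Sg$ is continuous on the strip and tends to $0$ as $t\to+\infty$, uniformly in $u$. It satisfies $\partial_tSg=i\partial_uSg$ inside the strip, so it is holomorphic there. Its values at $u=1$ and $u=0$ differ by $g(t)$. Finally,
\[
\sup|Sg|+\|\partial_tSg(\sigma+it)\|_{L^2}\ll\|g\|_*.
\]

Let $\chi$ be a smooth step which vanishes for $t\le t_0$ and equals $1$ for $t\ge t_0+1$. On a ball $\|g\|_*\le c\varepsilon$, the map
\[
g\longmapsto\chi(t)\,\Phi\bigl(\sigma+it,Sg(\sigma+it)\bigr)
\]
has both norm and Lipschitz constant $\ll I(t_0)$. It has a fixed point $g$, and we take $W=Sg$.

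For the last estimate, use a smooth step to write $g=g_1+g_2$, with $g_1$ supported in $t\le T+1$ and $g_2$ in $t\ge T$. Then $Sg_2\ll I(T)$. Above height $T+1$ the function $Sg_1$ is a bounded holomorphic function of $e(s)$ vanishing at $0$, and we apply Schwarz's lemma.
\end{proof}

\subsection{Two families of invariant curves}

Let $n$ be a large integer. We use interchangeably the three parameters
\[
\eta,\qquad\alpha=\frac1{n-\eta},\qquad E=E(\alpha)\qquad(\eta\in\C,\ |\eta|<3\sqrt n).
\]
They satisfy
\begin{equation}\label{dE}
E=n^{-2}\bigl(1+O(n^{-1/2})\bigr),\qquad dE/d\eta=2n^{-3}\bigl(1+O(n^{-1/2})\bigr).
\end{equation}

All the points at which $f$ is evaluated below have the form $(s,E)+O(n^{-3}+|s|^{-19})$, with $|\Re s|\le0.51n$ and $\Im s>M-\frac14|\Re s|$, where $M$ is a large constant. Such points belong to $\Dc$. Indeed, without the term $|s|^{-19}$ we have $\zeta=(1+o(1))s/n\in S_{0.55}$, and that term changes $\zeta^2$ by $O(|s|^{-17})$.

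Let $|\eta|<2\sqrt n$. Apply Lemma \ref{difference} with
\[
\Phi(s,W)=f\bigl((s,E)+W\bigr),\qquad\sigma=n/2,\qquad t_0=-n/10,\qquad\varepsilon=n^{-3}.
\]
By \eqref{fbound} we may take $\phi\ll|s|^{-16}$, so $I(t_0)\ll n^{-15}$. The map $\Gamma_+(s,E)=(s,E)+W(s,E)$ satisfies
\begin{equation}\label{abel}
\Gamma(s+1,E)=\widehat G\bigl(\Gamma(s,E)\bigr)
\end{equation}
for $\Re s=n/2$. The map $\widehat G$ has a local inverse, which differs from the translation by $(-1,0)$ by a term obeying the estimates \eqref{fbound}. By \eqref{abel} and Morera's theorem, $\Gamma_+$ extends holomorphically to $|\Re s-n/2|<4$, and there $\Gamma_+-\mathrm{id}\ll n^{-15}$.

Let $T(s,E)=(s-1/\alpha,E)$, where $\alpha$ is regarded as a function of $E$. By Proposition \ref{lambda} and analytic continuation, $\Psi\circ T=\Psi$ within bounded distance of the half-line $\Re s=n/2$, $\Im s\ge-n/10$. There the points $T\widehat G(s,E)$ and $\widehat GT(s,E)$ have the same image under $\Psi$. By \eqref{dE}, both lie within $O(n^3|s|^{-20})=O(|s|^{-17})$ of $T(s+1,E)$. They are therefore equal, by the injectivity in Proposition \ref{chart}. Hence
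\[
\Gamma_-=T\circ\Gamma_+\circ T^{-1}
\]
also satisfies \eqref{abel}, on the half-strip $|\Re(s+1/\alpha)-n/2|<4$, $\Im s>0$. On it we have $\Gamma_--\mathrm{id}\ll n^{-12}$ and
\begin{equation}\label{glue}
\Psi\bigl(\Gamma_-(s,E)\bigr)=\Psi\bigl(\Gamma_+(s+1/\alpha,E)\bigr).
\end{equation}
For $|\eta|<\sqrt n$, and on the half-strips of half-width $2$, Cauchy's inequalities with radius $\gg n^{-3}$ give $D\Gamma_\pm-\mathrm{Id}\ll n^{-9}$.

Now use \eqref{abel} in the region $\Im s>M$ to extend $\Gamma_+$ to the left as far as $\Re s=-8$, and $\Gamma_-$ to the right as far as $\Re s=8$. Summing \eqref{fbound} along the orbits, we obtain by induction
\begin{equation}\label{Gammabound}
\Gamma_\pm-\mathrm{id}\ll n^{-12}+|s|^{-19},\qquad D\Gamma_\pm-\mathrm{Id}\ll n^{-9}+|s|^{-17}.
\end{equation}
For fixed $n$, the last estimate of Lemma \ref{difference}, taken at half the height of $s$, also gives
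\begin{equation}\label{decay}
\Gamma_\pm-\mathrm{id}=o(1/|s|)\qquad(\Im s\to+\infty),
\end{equation}
uniformly in $E$.

Both maps are now defined for $|\Re s|<8$ and $\Im s>M$. There they are much closer to each other than to the identity.

\begin{prop}\label{splitting}
If $M$ is a large enough constant, then
\[
\Gamma_-(s,E)-\Gamma_+(s,E)\ll|e(s)|\qquad(|\Re s|<7,\ \Im s>M+2,\ |\eta|<\sqrt n),
\]
uniformly for large $n$.
\end{prop}

\begin{proof}
By \eqref{abel}, the difference $\Delta=\Gamma_--\Gamma_+$ satisfies
\[
\Delta(s+1)-\Delta(s)=K(s)\Delta(s),\qquad K=\int_0^1Df(\Gamma_++u\Delta)\,du\ll|s|^{-18}.
\]
The derivatives of $K$ on the imaginary axis obey the same bound, by Cauchy's inequalities. Apply Lemma \ref{difference} to the matrix-valued function $\Phi(s,W)=K(s)(\mathrm{Id}+W)$, with $\sigma=0$, $t_0=M+1$ and $\varepsilon=1$. We get a solution $V=\mathrm{Id}+O(M^{-17})$ of $V(s+1)=(\mathrm{Id}+K(s))V(s)$.

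The function $V^{-1}\Delta$ takes the same values on the two sides of the half-strip. It is bounded, and it tends to $0$ by \eqref{decay}. Schwarz's lemma in the variable $e(s)$ gives the estimate for $0\le\Re s\le1$. The difference equation extends it to $|\Re s|<7$.
\end{proof}

\subsection{The return map}\label{sec:return}

Fix $M$ so that Proposition \ref{splitting} holds and $|D\Gamma_+-\mathrm{Id}|\le\frac12$ for large $n$. Let $c_0>0$ be a small constant, put $w=e(s)$, and suppose that $|\Re s|<6$ and
\begin{equation}\label{polydisk}
|w|<c_0n^{-5/2},\qquad|\eta|<\tfrac12\sqrt n.
\end{equation}
By \eqref{dE}, the ball of radius $\frac12n^{-5/2}$ about $(s,E)$ lies in the domain of \eqref{Gammabound}. By Proposition \ref{splitting} and the contraction principle, it contains a unique solution $(s',E')$ of
\begin{equation}\label{horn}
\Gamma_+(s',E')=\Gamma_-(s,E),
\end{equation}
and $(s',E')-(s,E)\ll|w|$. By \eqref{abel} and uniqueness, this difference is $1$-periodic in $s$. In terms of $\eta$ we may therefore write
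\[
s'=s+w\,A_1(w,\eta),\qquad\eta'=\eta+n^3w\,A_2(w,\eta),
\]
where $A_1$ and $A_2$ are holomorphic on \eqref{polydisk} and bounded by an absolute constant. We define
\[
G^\sharp(s,\eta)=(s'+\eta',\ \eta'),\qquad\Theta_n(G)=A_2(0,0).
\]
The map $G^\sharp$ has the form \eqref{form} in the variables $(s,\eta)$, with coefficients $A_1+n^3A_2$ and $n^3A_2$. In particular
\begin{equation}\label{kappasharp}
\kappa(G^\sharp,0)=n^3\Theta_n(G).
\end{equation}

Put $H(s,\eta)=\Psi(\Gamma_-(s,E))$. Then $H(s+1,\eta)=G(H(s,\eta))$. By \eqref{infinity} and \eqref{decay},
\begin{equation}\label{Hinf}
H(s,\eta)=\Bigl(\alpha s+\frac{\log\lambda(\alpha)}{2\pi i},\ \alpha\Bigr)+o(1)\qquad(\Im s\to+\infty),
\end{equation}
uniformly for $|\Re s|\le7$ and $|\eta|\le2$.

\begin{prop}\label{return}
If $|\Re s|\le2$, $|w|<c_0n^{-5/2}$ and $|\eta|,|\eta'|\le1$, then
\[
G^n\bigl(H(s,\eta)\bigr)=H\bigl(G^\sharp(s,\eta)\bigr),
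\]
and the intermediate iterates lie in $\D^2$.
\end{prop}

\begin{proof}
Choose an integer $j$ with $|\Re s'+j-n/2|\le1$. By \eqref{horn}, \eqref{abel} and \eqref{glue},
\[
G^j\bigl(H(s,\eta)\bigr)=\Psi\bigl(\Gamma_+(s'+j,E')\bigr)=H(s'+j-n+\eta',\ \eta').
\]
We apply \eqref{abel} another $n-j$ times. All the points met are values of $\Psi$.
\end{proof}

\subsection{Functional equation at the rationals}

\begin{prop}\label{transfer}
Let $\alpha=p/q$ be in lowest terms, and suppose that $\eta=n-q/p\in[-\frac12,\frac12]$. Then
\[
q^2\,|\kappa(G,\alpha)|\,|\lambda(\alpha)|^q=p^2\,|\kappa(G^\sharp,\eta)|.
\]
\end{prop}

\begin{proof}
The denominator of $\eta$ is $p$. Let $(w,\eta_1)$ tend to $(0,\eta)$ along the curve $d_1=0$ of $G^\sharp$, with $w=e(s)$ and $0\le\Re s<1$. Then $\eta_1-\eta=O(w)$, and Lemma \ref{kappa} gives
\[
(G^\sharp)^p(s,\eta_1)=(s+np-q,\ \eta_1+d),\qquad d=\bigl(\kappa(G^\sharp,\eta)+o(1)\bigr)w^p.
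\]
The map $G$ is invertible near its fixed point $(0,\alpha)$. For $\Im s$ large and $\eta_1$ near $\eta$, the relation $H(s+1,\cdot)=G(H(s,\cdot))$ therefore extends $H$, and Proposition \ref{return} with it, to any bounded range of $\Re s$. Applying that proposition $p$ times, and then $G^{q-np}$, we find
\[
G^q\bigl(H(s,\eta_1)\bigr)=H(s,\eta_1+d).
\]
By \eqref{Hinf} and Cauchy's formula, $\partial_\eta H=(O(|s|),\ \alpha^2+o(1))$ at the points concerned. So at the point $H(s,\eta_1)$ the quantities attached to $G$ satisfy
\[
d_1=O(|sd|),\qquad d_2=(\alpha^2+o(1))\,d,\qquad|z|^q=(1+o(1))\,|\lambda(\alpha)|^q|w|^p.
\]
Since $sz\to0$, we have $zd_1=o(|z|^q)$. Lemma \ref{kappa} now gives the result.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{renorm}}

\noindent$\bullet$ \emph{The invariant class.} Apply Proposition \ref{transfer} to $F$ and $\alpha=1/n$. With \eqref{kappasharp} it gives
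\[
|\Theta_n(F)|=\frac1n\,|\kappa(F,1/n)|\,|\lambda_F(1/n)|^n.
\]
Since $\mu(F)=0$, we have $|\lambda_F(1/n)|^n\asymp(4\pi/n^2)^n$ by \eqref{loglambda}. Proposition \ref{lower} then shows that $|\Theta_n(F)|\gg1$.

Let $G\in\Gc_\theta$ with $\theta<1$. For $|t|<1$, the map with coefficients $1+t(P-1)/\theta$ and $1+t(Q-1)/\theta$ belongs to $\Gc_1$. Along this family $\Theta_n$ and $\mu$ are holomorphic in $t$ and uniformly bounded. Schwarz's lemma gives
\[
\Theta_n(G)-\Theta_n(F)\ll\theta,\qquad\mu(G)\ll\theta.
\]
We fix $\theta$ so small that $|\Theta_n(G)|\asymp1$ and $|\mu(G)|\le\frac12$ for all $G\in\Gc_\theta$ and all large $n$.

Put $\Lambda=n^3\Theta_n(G)$. We define $\Rc_nG$ to be the map $G^\sharp$ written in the coordinates $z=\Lambda w$, $y=\eta$. Its coefficients are
\[
P=(A_2+n^{-3}A_1)/\Theta_n(G),\qquad Q=A_2/\Theta_n(G),
\]
so $Q(0,0)=1$. On $\D^2$ we have $w\ll n^{-3}$ and $|\eta|<1$. Schwarz's lemma on the much larger polydisk \eqref{polydisk} gives
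\[
A_2(w,\eta)-\Theta_n(G)\ll|w|n^{5/2}+|\eta|n^{-1/2}\ll n^{-1/2}.
\]
Thus $P$ and $Q$ are $1+O(n^{-1/2})$. In particular $\Rc_nG\in\Gc_\theta$ for $n\ge N$, where we take $N\ge5$ large enough.

\medskip
\noindent$\bullet$ \emph{The rational case.} Put
\[
\gamma(\alpha)=\log|\lambda(\alpha)|-2\log\alpha-\alpha\log|\Lambda|,\qquad c(G)=3+2\Re\mu(G).
\]
Since $\log|\Lambda|=-3\log\alpha+O(1)$, the estimates \eqref{gamma} follow from \eqref{loglambda} and from Cauchy's inequality in the sector. We have $\kappa(G^\sharp,\eta)=\Lambda^p\kappa(\Rc_nG,\eta)$, so Proposition \ref{transfer} is exactly \eqref{eqrat}.

\medskip
\noindent$\bullet$ \emph{The irrational case.} Let $0<R<\varrho(\Rc_nG,\eta)$. Parametrize the invariant disk of $\Rc_nG$ by $t=\Lambda e(\vartheta)$, on the half-plane $|\Lambda e(\vartheta)|<R$. In the coordinates of $G^\sharp$ the disk is given by
\[
s(\vartheta)=\vartheta+u(t),\qquad\eta(\vartheta)=\eta+v(t),
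\]
where $u$ is bounded, $|\eta(\vartheta)|<1$ and $|e(s(\vartheta))|<1/|\Lambda|$. On it $G^\sharp$ acts by $\vartheta\mapsto\vartheta+\eta$.

Consider the points $H(s(\vartheta)-j,\eta(\vartheta))$ with $j\in\Z$ and $|\Re s(\vartheta)-j|\le4$. For fixed $\vartheta$ they are consecutive points of one orbit of $G$. By Proposition \ref{return}, this orbit goes on within $\D^2$ to the points attached to $\vartheta+\eta$. All their forward iterates therefore exist and lie in $\D^2$. For large $\Re\vartheta$ we may thus define
\[
\widetilde H(\vartheta)=G^j\bigl(H(s(\vartheta)-j,\eta(\vartheta))\bigr),
\]
independently of the choice of $j$. This map is holomorphic, and
\[
\widetilde H(\vartheta+1)=G\bigl(\widetilde H(\vartheta)\bigr),\qquad\widetilde H(\vartheta+n)=\widetilde H(\vartheta+\eta),
\]
the second relation coming from Proposition \ref{return}.

So $\widetilde H$ has the period $n-\eta=1/\alpha$, and we can write $\widetilde H(\vartheta)=h(\lambda(\alpha)e(\alpha\vartheta))$. The map $h$ is holomorphic, with values in $\D^2$, on the punctured disk of radius $|\lambda(\alpha)|(R/|\Lambda|)^\alpha$. It satisfies $G(h(t))=h(e(\alpha)t)$, and by \eqref{Hinf} it extends to $0$ with the normalization \eqref{curve}. Hence
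\[
\varrho(G,\alpha)\ge|\lambda(\alpha)|\,(R/|\Lambda|)^\alpha.
\]
Letting $R$ tend to $\varrho(\Rc_nG,\eta)$ gives \eqref{eqirr}.\qed

\section{The function $\Upsilon$ and its expansion in a series}\label{sec:series}

Let $\alpha\in\HT_N$. We may suppose $\alpha=\alpha_0$. Put $G_0=F$ and
\[
G_{j+1}=\begin{cases}\Rc_{a_{j+1}}G_j&\text{if }\eta_j>0,\\(\Rc_{a_{j+1}}G_j)^*&\text{if }\eta_j<0,\end{cases}\qquad\gamma_j=\gamma_{G_j,a_{j+1}}.
\]
All these maps belong to $\Gc_\theta$. The maps $G_0,\dots,G_k$ and the functions $\gamma_0,\dots,\gamma_{k-1}$ depend only on the cell of depth $k$ containing $\alpha$.

\begin{proof}[Proof of Proposition \ref{series}]
On the cell of depth $k$ containing $\alpha$, consider the function
\[
\Sigma_k=\sum_{j<k}\beta_{j-1}\bigl(2\log\alpha_j+\gamma_j(\alpha_j)\bigr).
\]
As $k\to\infty$, its value at $\alpha$ tends to
\[
\Sigma=-2B(\alpha)+\sum_{j\ge0}\beta_{j-1}\gamma_j(\alpha_j).
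\]
By Lemma \ref{distortion} and \eqref{gamma}, its oscillation on the cell is $O(\beta_{k-1})$, which tends to $0$. We must show that $\log r(\alpha)=\Sigma$.

Let $p/q$ be the point of the cell at which $\alpha_k=0$. There $\beta_{k-1}=1/q$, so $|\alpha-p/q|\ll q^{-2}$ by Lemma \ref{distortion}. Applying \eqref{eqrat} and \eqref{sym} $k$ times, and using $\ell(G_k,0)=0$, we get $\ell(F,p/q)=\Sigma_k(p/q)$. For $0<R<r(\alpha)$ and large $k$, Proposition \ref{upper} gives
\[
\Sigma_k(p/q)\ge\log R-\frac{2\log q}q.
\]
Hence $\log r(\alpha)\le\Sigma$.

Now let $\omega_k$ be the point of the cell at which $\alpha_k=\sqrt2-1$. By \eqref{eqirr}, \eqref{sym} and Lemma \ref{siegel},
\[
\log\varrho(F,\omega_k)\ge\Sigma_k(\omega_k)-O(\beta_{k-1})=\Sigma+o(1).
\]
The corresponding curves take their values in $\D^2$, and $\omega_k\to\alpha$. By Montel's theorem a subsequence converges locally uniformly on $|t|<\exp\Sigma$. The limit has the form \eqref{curve} and satisfies $F(h(t))=h(e(\alpha)t)$. Hence $\log r(\alpha)\ge\Sigma$.
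\end{proof}

\section{Local behaviour of $\Upsilon$ and end of the proof of Theorem \ref{main}}\label{sec:end}

The functions $\gamma_j$ are uniformly bounded. The series of Proposition \ref{series} therefore converges on all of $\HT_N$, and we use it to extend $\Upsilon$. Put
\[
\Upsilon_k(\alpha)=\sum_{j\ge k}\frac{\beta_{j-1}}{\beta_{k-1}}\gamma_j(\alpha_j)=\gamma_k(\alpha_k)+\alpha_k\Upsilon_{k+1}(\alpha).
\]
These functions are uniformly bounded, and \eqref{gamma} gives
\begin{equation}\label{tail}
\Upsilon_k(\alpha)=\log(4\pi)+c(G_k)\,\alpha_k\log\alpha_k+O(\alpha_k).
\end{equation}
For $k=0$ this is \eqref{atzero}.

Since $\Upsilon(\alpha)=\Upsilon(\|\alpha\|)$, it is enough to work in $(0,\frac12)$. If $\alpha,\alpha'\in\HT_N$ lie in the same cell of depth $k$, Lemma \ref{distortion} gives
\begin{align}
\Upsilon(\alpha)-\Upsilon(\alpha')&=\beta_{k-1}\bigl(\Upsilon_k(\alpha)-\Upsilon_k(\alpha')+O(|\alpha_k-\alpha_k'|)\bigr),\label{local}\\
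|\alpha-\alpha'|&\asymp\beta_{k-1}^2\,|\alpha_k-\alpha_k'|,\label{scale}
\end{align}
where $\beta_{k-1}$ is evaluated at $\alpha$.

\subsection{Modulus of continuity}

Let $\alpha\ne\alpha'$, let $k$ be the first index at which their symbols differ, and put $d=|\alpha_k-\alpha_k'|$. The map $G_k$ is the same for both numbers. By \eqref{local} and \eqref{scale}, it suffices to prove that
\begin{equation}\label{goal}
\Upsilon_k(\alpha)-\Upsilon_k(\alpha')\ll d^{1/2}.
\end{equation}

\noindent\emph{First case}: $a_{k+1}\ne a_{k+1}'$. Since $\alpha_{k+1},\alpha_{k+1}'\le\frac14$, we have $|1/\alpha_k-1/\alpha_k'|\ge\frac12$. Thus $d\ge\frac12\alpha_k\alpha_k'$, which implies $\max(\alpha_k,\alpha_k')\ll d^{1/2}$. The function $u\log u$ is $1/2$-H\"older on $[0,\frac12]$, so \eqref{goal} follows from \eqref{tail}.

\smallskip
\noindent\emph{Second case}: $a_{k+1}=a_{k+1}'$ and the signs differ. The function $\gamma_k$ is then the same for both numbers, and
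\[
d=\alpha_k\alpha_k'(\alpha_{k+1}+\alpha_{k+1}')\asymp\alpha_k^2(\alpha_{k+1}+\alpha_{k+1}').
\]
By \eqref{tail}, $\Upsilon_{k+1}(\alpha)=\log(4\pi)+O(\alpha_{k+1}^{1/2})$, and similarly for $\alpha'$. Together with \eqref{gamma}, this gives
\[
\Upsilon_k(\alpha)-\Upsilon_k(\alpha')\ll d\log(1/\alpha_k)+\alpha_k(\alpha_{k+1}+\alpha_{k+1}')^{1/2}\ll d^{1/2}.
\]

\subsection{Optimality of the exponent}

Fix two Brjuno numbers $u,u'\in\HT_N$ with $0<u'<u^2$ and $u$ small. A non-empty relatively open subset of $\HT_N\cap(0,\frac12)$ contains all the points of $\HT_N$ in some cell of arbitrarily large depth $k$ that meets $\HT_N$. In such a cell take $\alpha$ and $\alpha'$ with $\alpha_k=u$ and $\alpha_k'=u'$. Since $c(G_k)\ge2$, the relations \eqref{tail} and \eqref{local} give
\[
|\Upsilon(\alpha)-\Upsilon(\alpha')|\ge\beta_{k-1}\bigl(2u\log(1/u)-O(u)\bigr)\ge u\,\beta_{k-1},
\]
provided $u$ was chosen small enough. On the other hand $|\alpha-\alpha'|\ll\beta_{k-1}^2$ by \eqref{scale}, and $\beta_{k-1}\to0$ as $k\to\infty$. No exponent greater than $1/2$ is therefore admissible. Theorem \ref{main} is proved.\qed

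\begin{thebibliography}{99}
\footnotesize

\bibitem{BG1} A. Berretti and G. Gentile, Bryuno function and the standard map, \emph{Comm. Math. Phys.} \textbf{220} (2001), 623--656.

\bibitem{BG2} A. Berretti and G. Gentile, Scaling of the critical function for the standard map: some numerical results, \emph{Nonlinearity} \textbf{17} (2004), 649--670.

\bibitem{BC} X. Buff and A. Ch\'eritat, The Brjuno function continuously estimates the size of quadratic Siegel disks, \emph{Ann. of Math.} \textbf{164} (2006), 265--312.

\bibitem{CM} C. Chavaudret and S. Marmi, Analytic linearization of a generalization of the semi-standard map: radius of convergence and Brjuno sum, \emph{Discrete Contin. Dyn. Syst.} \textbf{42} (2022), 3077--3101.

\bibitem{CC} D. Cheraghi and A. Ch\'eritat, A proof of the Marmi--Moussa--Yoccoz conjecture for rotation numbers of high type, \emph{Invent. Math.} \textbf{202} (2015), 677--742.

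\bibitem{Chirikov} B. V. Chirikov, A universal instability of many-dimensional oscillator systems, \emph{Phys. Rep.} \textbf{52} (1979), 263--379.

\bibitem{Davie} A. M. Davie, The critical function for the semistandard map, \emph{Nonlinearity} \textbf{7} (1994), 219--229.

\bibitem{Davie2} A. M. Davie, Renormalisation for analytic area-preserving maps, unpublished manuscript.

\bibitem{Gelfreich} V. G. Gelfreich, A proof of the exponentially small transversality of the separatrices for the standard map, \emph{Comm. Math. Phys.} \textbf{201} (1999), 155--216.

\bibitem{GP} J. M. Greene and I. C. Percival, Hamiltonian maps in the complex plane, \emph{Physica D} \textbf{3} (1981), 530--548.

\bibitem{IS} H. Inou and M. Shishikura, The renormalization for parabolic fixed points and their perturbation, preprint, 2006.

\bibitem{Marmi} S. Marmi, Critical functions for complex analytic maps, \emph{J. Phys. A} \textbf{23} (1990), 3447--3474.

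\bibitem{MMY} S. Marmi, P. Moussa and J.-C. Yoccoz, The Brjuno functions and their regularity properties, \emph{Comm. Math. Phys.} \textbf{186} (1997), 265--293.

\bibitem{MM} P. Moussa and S. Marmi, Diophantine conditions and real or complex Brjuno functions, arXiv:math/9912019.

\bibitem{Poschel} J. P\"oschel, On invariant manifolds of complex analytic mappings near fixed points, \emph{Exposition. Math.} \textbf{4} (1986), 97--109.

\bibitem{Suris} Yu. B. Suris, On the complex separatrices of some standard-like maps, \emph{Nonlinearity} \textbf{7} (1994), 1225--1236.

\bibitem{Tangerman} F. M. Tangerman, Boundaries of Siegel disks for conservative systems, arXiv:2605.20953.

\bibitem{Treschev} D. Treschev, Width of stochastic layers in near-integrable two-dimensional symplectic maps, \emph{Physica D} \textbf{116} (1998), 21--43.

\bibitem{Yoccoz} J.-C. Yoccoz, Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques, \emph{Ast\'erisque} \textbf{231} (1995), 3--88.

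\end{thebibliography}

\end{document}
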